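\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Div}{div}

\title{No loss of genus for genus-$g$ helicoids containing their axis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Bernstein and Breiner proved a compactness theorem for genus-$g$ helicoids that allows the genus to drop in the limit, and left open whether it ever does. We show that it does not when the surfaces contain their axis. Thus, for every $g$, these surfaces form a compact space modulo similarities. The proof rests on a balancing formula for groups of handles that drift apart, which needs no symmetry. When the surfaces contain their axis, we show that every force in this formula is attractive.
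\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the compactness of $\E(1,g)$, the space of complete, properly embedded minimal surfaces in $\Real^3$ with one end and genus $g\geq1$. Such a surface is asymptotic to a helicoid \cite{BBconf,MP}, and we call the axis of this helicoid the \emph{axis} of the surface. After a similarity we may assume the surface is \emph{normalized}, meaning that its axis is vertical and its pitch is $1$ (Definition \ref{MassDef}).

The space $\E(1,1)$ is compact modulo similarities. This was proved by Hoffman and White \cite{HW} for symmetric surfaces, and by Bernstein and Breiner \cite{BBone} in general. More recently, Ji, Liu, Xie and Yang \cite{JLXY} showed that the symmetric genus-one helicoid is unique. For $g\geq2$, Bernstein and Breiner \cite{BB} obtained limits in $\bigcup_{k\leq g}\E(1,k)$, but could not exclude that some handles escape to infinity. We exclude this, in every genus, for surfaces that contain their axis. This class includes the examples of Weber, Hoffman and Wolf \cite{WHW}, those of \cite{HW}, and the examples of every genus due to Hoffman, Traizet and White \cite{HTW}.

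\begin{thm}\label{MainThm}
Suppose $\Sigma_i\in\E(1,g)$ ($g\geq1$) are normalized and contain the $x_3$-axis. Then, after vertical translations, a subsequence converges smoothly on compact subsets of $\Real^3$, with multiplicity one, to a normalized surface $\Sigma_\infty\in\E(1,g)$ that contains the $x_3$-axis.

Moreover, there is a $C=C(g)$ so that every such surface has $|A|\leq C$ and carries all of its genus in a ball of radius $C$.
\end{thm}

The obstruction to losing genus is not local. It is an interaction between distant handles that travels along the end. In Section \ref{DefSec} we attach to each $\Sigma\in\E(1,g)$ a complex number $c(\Sigma)$, its \emph{mass}, which is the first coefficient by which its Weierstrass data differ from those of the helicoid. Seen from far away, a group of handles acts as a dipole of strength $c$, and two groups exert on each other a force proportional to the inverse cube of their distance. The next theorem makes this precise. It assumes no symmetry.

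\begin{thm}\label{BalanceThm}
Suppose $\Sigma_i\in\E(1,g)$ ($g\geq1$) are normalized. After passing to a subsequence, there are normalized surfaces $S_j\in\E(1,g_j)$, points $p_i^j\in\Real^3$ and real numbers $d_i^1<\dots<d_i^l$, where $1\leq j\leq l$, so that:
\begin{enumerate}
\item $g_j\geq1$, $g_1+\dots+g_l=g$, and $\Sigma_i-p_i^j\to S_j$ smoothly on compact subsets of $\Real^3$ with multiplicity one.
\item $d_i^{j+1}-d_i^j\to\infty$ and $x_3(p_i^k)-x_3(p_i^j)=d_i^k-d_i^j+O(1)$.
\item If $l\geq2$ and $\delta_i^k=\min_{j\neq k}|d_i^k-d_i^j|$, then for each $k$
\begin{equation}\label{Balance}
\lim_{i\to\infty}\ \sum_{j\neq k}\re\big(c(S_j)\,c(S_k)\big)\left(\frac{\delta_i^k}{d_i^k-d_i^j}\right)^3=0 .
\end{equation}
\end{enumerate}
\end{thm}

To use \eqref{Balance} one must know the sign of the forces. The axis provides it.

\begin{thm}\label{SignThm}
If $\Sigma\in\E(1,g)$ ($g\geq1$) is normalized and contains a vertical line, then $c(\Sigma)$ is real and positive.
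\end{thm}

The highest group of handles is then pulled down by all the others and cannot be in equilibrium. The same reasoning reduces the general problem to an inequality in lower genus.

\begin{cor}\label{GeneralCor}
Suppose $|\im c(S)|<\re c(S)$ for every normalized $S\in\E(1,k)$ with $1\leq k<g$. This holds, in particular, if every such $S$ contains its axis. Then $\E(1,g)$ is compact modulo similarities.
\end{cor}

\begin{rem}
We do not prove this inequality for surfaces that do not contain their axis. So for $g\geq2$ the compactness of the whole of $\E(1,g)$ is not settled here.
\end{rem}

Theorem \ref{BalanceThm} is proved in Section \ref{SepSec}. Its starting point is the decomposition into uniformly collapsing handles from \cite{BB}, which depends on the lamination theory of Colding and Minicozzi \cite{CM5}. After that the argument is complex analysis. Comparing the scale of the genus with the pitch by contour integrals was done for $g=1$ in \cite{BBone}. Deriving a balancing law from a conserved flux is an idea of Traizet \cite{Tr}, and \cite{HTW} uses it to control catenoidal necks that escape horizontally. Here the escaping objects are entire helicoids with handles, and the conserved quantity is the torque (cf.\ \cite{KKS}). Theorem \ref{SignThm} is proved in Section \ref{SignSec}, by combining a first variation formula that is sharp on the helicoid with a length--area argument in the style of Ahlfors. Section \ref{MainSec} puts the two together.

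All surfaces are oriented, with unit normal $n$ and second fundamental form $A$, and limits carry the limiting orientation. We write $X=x_1+ix_2$ for the horizontal position. Constants $C$ and those implicit in $O(\cdot)$ never depend on the index of a sequence.

\section{Separation of the Genus}\label{SepSec}
The plan is to remove from $\Sigma_i$ the pieces that carry the genus and to show that the logarithm of the Gauss map is a global coordinate on what is left. In this coordinate the height function is a linear function plus one decaying term for each piece. The balancing formula then becomes a residue computation.

\subsection{Analytic definitions}\label{DefSec}
Let $G$ be the stereographic projection of the Gauss map and let $dh=dx_3+i\,dx_3^*$ be the height differential. The Weierstrass representation gives
\begin{equation}\label{Weier}
dX=\tfrac12\big(\overline{G^{-1}dh}-G\,dh\big).
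\end{equation}
We use the following description of the end, which is Theorem 1.1 and Corollary 1.2 of \cite{BBconf}.

\begin{thm}\label{EndThm}
Each $\Sigma\in\E(1,g)$ is conformally a once-punctured compact Riemann surface. After a rotation that makes the axis vertical, $dh$ and $dG/G$ have double poles at the puncture. Near the puncture $z=x_3+ix_3^*$ is single-valued and $G=\exp(iz/\alpha+F)$, where $\alpha\in\Real\setminus\{0\}$ and $F$ extends holomorphically over the puncture.
\end{thm}

Hence $w=-i\log G$ maps a neighborhood of the end biholomorphically onto a set $\{|w|>R\}$. We write $w=\theta+i\sigma$. On this set
\begin{equation}\label{MassEq}
\frac{dz}{dw}=\alpha\Big(1+\frac{c}{w^2}+O(w^{-3})\Big).
\end{equation}

\begin{defn}\label{MassDef}
The number $\alpha$ is the \emph{pitch} of $\Sigma$ and $c=c(\Sigma)$ is its \emph{mass}. We say $\Sigma$ is \emph{normalized} if its axis is vertical and $\alpha=1$.
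\end{defn}

The mass does not depend on the branch of $w$, and it is unchanged by translations and homotheties. Reflection in a vertical plane changes the sign of $\alpha$, so every element of $\E(1,g)$ is similar to a normalized one.

The form $dh$ vanishes exactly where $G$ has a zero or a pole. So the Hopf differential $dh\cdot dw$ is holomorphic on $\Sigma$, with a pole of order four at the puncture. Counting with multiplicity,
\begin{equation}\label{Count}
dh\text{ has $2g$ zeros},\qquad dh\cdot dw\text{ has $4g$ zeros}.
\end{equation}

The next lemma lets us integrate \eqref{Weier} near infinity.

\begin{lem}\label{PrimLem}
Let $u=u_0+u_2\omega^{-2}+O(\omega^{-3})$ be bounded and holomorphic on $\{|\omega|>R\}$. Suppose $\oint e^{\pm i\omega}u\,d\omega=0$ over circles $|\omega|=R'>R$. Then there are functions $f_\pm$, holomorphic on $\{|\omega|>R\}\cup\{\infty\}$, with
\[
(e^{\pm i\omega}f_\pm)'=e^{\pm i\omega}u,\qquad f_\pm=\mp iu+O(\omega^{-3}),\qquad \sup_{|\omega|\geq2R}|f_\pm|\leq\sqrt2\sup|u| .
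\]
\end{lem}
\begin{proof}
We treat $f_+$; the other case follows on replacing $\omega$ by $-\omega$. By hypothesis $e^{i\omega}u$ has a single-valued primitive $F$. Since $|F'|\leq Ce^{-\im\omega}$, we may normalize $F$ to tend to $0$ along every ray that points into the upper half-plane.

From a point with $|\omega|\geq2R$, the disk of radius $R$ subtends an angle of at most $\pi/3$. So one of the two rays from $\omega$ with directions $e^{i\pi/4}$ and $e^{3i\pi/4}$ misses the disk. Integrating along this ray gives $|F(\omega)|\leq\sqrt2\,e^{-\im\omega}\sup|u|$. Thus $f_+=e^{-i\omega}F$ obeys the stated bound and extends holomorphically over $\infty$.

Finally, $f_+=-iu+if_+'$ and $f_+'=O(\omega^{-2})$. Hence $f_+$ has no $\omega^{-1}$ term, and so $f_+'=O(\omega^{-3})$.
\end{proof}

Let $\Sigma$ be normalized. The forms $G^{\pm1}dh$ are holomorphic on $\Sigma$, so they have no period around the end. Lemma \ref{PrimLem} therefore applies to $u=dz/dw$, and \eqref{Weier} gives a constant $a\in\mathbb C$ with
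\begin{equation}\label{Asymp}
X-a=-ie^{i\theta}\Big(\sinh\sigma+\tfrac12\big(e^{\sigma}\,\overline{a_-(w)}-e^{-\sigma}a_+(w)\big)\Big).
\end{equation}
Here $a_\pm=\pm if_\pm-1=O(w^{-2})$ are holomorphic at $\infty$. The line $\{X=a\}$ is the axis.

\subsection{Limits at the scale of the handles}
We quote the results of \cite{BB} in the following form.

\begin{thm}\label{BBThm}
Let $\Sigma_i\in\E(1,g)$, $g\geq1$. After passing to a subsequence there are, for $1\leq j\leq l$, surfaces $S_j\in\E(1,g_j)$ with $g_j\geq1$ and $\sum g_j=g$, points $p_i^j$, scales $\lambda_i^j>0$, and pairwise disjoint compact subsurfaces $\Gamma_i^j\subset\Sigma_i$ of genus $g_j$, with the following property. For each compact domain $D\subset S_j$ and all large $i$, the surface $(\Sigma_i-p_i^j)/\lambda_i^j$ contains a normal graph over $D$, and these graphs tend to $D$ smoothly. If $D$ is large enough, they contain $(\Gamma_i^j-p_i^j)/\lambda_i^j$.
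\end{thm}

To read this off from \cite{BB}, rescale so that the outer scale of the genus is $1$. If the curvature stays bounded, Theorem 2.8 of \cite{BB} gives the statement with $l=1$. Otherwise Proposition 2.12 of \cite{BB} gives disjoint uniformly collapsing handles $\Gamma_i^j$ of total genus $g$. Their convergence after rescaling is the first step in the proof of Lemma 2.10 there.

For the rest of this section the $\Sigma_i$ are normalized and the conclusion of Theorem \ref{BBThm} holds.

\begin{lem}
Each $S_j$ has a vertical axis.
\end{lem}
\begin{proof}
By Theorem \ref{EndThm}, the Gauss map of $S_j$ takes every value not parallel to its axis infinitely often. If the axis were not vertical, $S_j$ would have infinitely many horizontal tangent planes. The Gauss map is open, so any finite number of these persist on $\Sigma_i$ for large $i$. This contradicts \eqref{Count}.
\end{proof}

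Multiply the $\lambda_i^j$ by constants so that $S_j$ has pitch $\epsilon_j=\pm1$. Let $w^j$ be a branch of $-i\log G$ on the end of $S_j$. Fix $R_0$ so large that, for each $j$, $w^j$ is a coordinate and $dh\neq0$ on a neighborhood of $\{|w^j|\geq R_0\}$.

Given $R\geq R_0$ and $i$ large, there is a branch $w_i^j$ of $-i\log G$ on $\Sigma_i$ that is close to $w^j$ on the graph over a neighborhood of $\{R_0\leq|w^j|\leq R\}$. Let $C_i^j(R)\subset\Sigma_i$ be the compact domain bounded by the curve $|w_i^j|=R$. It has genus $g_j$. After increasing $R_0$, we may assume $\Gamma_i^j\subset C_i^j(R_0)$. Let $P_i(R)$ be the complement in $\Sigma_i$ of the interiors of the $C_i^j(R)$.

\begin{lem}\label{CoordLem}
For each $R\geq R_0$ and all large $i$, the domains $C_i^j(R)$ are pairwise disjoint, and $z$ and $w$ are single-valued on $P_i(R)$. There are $d_i^j\in2\pi\mathbb Z$, independent of $R$, so that $w$ maps $P_i(R)$ biholomorphically onto
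\[
\mathbb C\setminus\bigcup_j\{|w-d_i^j|<R\},
\]
and $w=w_i^j+d_i^j$ near the $j$-th boundary curve. Moreover, $|d_i^j-d_i^k|\to\infty$ for $j\neq k$.
\end{lem}
\begin{proof}
Suppose $C_i^j(R)$ meets $C_i^k(R)$ along a subsequence, with $j\neq k$ and, say, $\lambda_i^k\leq\lambda_i^j$. The intrinsic diameter of $C_i^k(R)$ is $O(\lambda_i^k)$ and $S_j$ is complete. So $C_i^k(R)\subset C_i^j(R')$ for some fixed $R'$. Then $C_i^j(R')$ has genus $g_j$ but contains the disjoint subsurfaces $\Gamma_i^j$ and $\Gamma_i^k$, whose total genus is larger. This is impossible.

Since $\sum g_j=g$, the domain $P_i(R)$ is planar, and its first homology is generated by its boundary curves. By \eqref{Count} for $S_j$ and smooth convergence, $C_i^j(R)$ contains $2g_j$ zeros of $dh$ and $4g_j$ zeros of $dh\cdot dw$. By \eqref{Count} for $\Sigma_i$, there are no others. Hence $dh$ and $dw$ are holomorphic and nowhere zero on $P_i(R)$.

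Neither form has a period along $\partial C_i^j(R)$: this curve bounds a domain on which $dh$ is holomorphic, and $w_i^j$ is single-valued near it. So $z$ and $w$ are single-valued. Fix the branch of $w$ on $P_i(R_0)$ and define $d_i^j=w-w_i^j\in2\pi\mathbb Z$.

The map $w$ sends $\partial C_i^j(R)$ diffeomorphically to the circle $|w-d_i^j|=R$, and sends the adjacent part of $P_i(R)$ to the outside of this circle. Attach to each boundary curve the disk bounded by the corresponding circle, and fill in the puncture, where $w$ has a simple pole. This extends $w$ to a local homeomorphism from a sphere to the Riemann sphere, which must be a homeomorphism. In particular the disks are disjoint, so $|d_i^j-d_i^k|\geq2R$. As $R$ was arbitrary, the last assertion follows.
\end{proof}

Pass to a subsequence and relabel so that $d_i^1<\dots<d_i^l$. Since $\Sigma_i$ is normalized, $z-w$ is bounded at infinity. The Cauchy integral formula on $P_i(R_0)$ then gives
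\begin{equation}\label{Decomp}
z=w+e_i+\sum_{j=1}^l\psi_i^j(w-d_i^j).
\end{equation}
Here $e_i$ is a constant, and $\psi_i^j(\omega)$ is holomorphic for $|\omega|\geq R_0$ and vanishes at $\infty$. It is the part of negative degree in the Laurent series of $z$ about $d_i^j$.

\begin{prop}\label{ScaleProp}
For each $j$ we have $\epsilon_j=1$ and $\lambda_i^j\to1$. There are numbers $c_i^j\to c(S_j)$ so that, uniformly in $i$ and $|\omega|\geq R_0$,
\begin{equation}\label{Psi}
\psi_i^j(\omega)=O(\omega^{-1}),\qquad(\psi_i^j)'(\omega)=c_i^j\,\omega^{-2}+O(\omega^{-3}).
\end{equation}
\end{prop}
\begin{proof}
Put $\omega=w-d_i^j$. Near the circle $|\omega|=R_0$, the function $(\lambda_i^j)^{-1}dz/dw$ converges to the corresponding function on $S_j$, which is $\epsilon_j(1+c(S_j)\omega^{-2}+\cdots)$. We compare the two Laurent series.

The parts of negative degree show that $\psi_i^j/\lambda_i^j$ converges uniformly on $\{|\omega|\geq R_0\}$. In particular $|(\psi_i^j)'(\omega)|\leq C\lambda_i^j|\omega|^{-2}$. The constant terms, together with \eqref{Decomp} and Lemma \ref{CoordLem}, give
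\[
\lambda_i^j\big(\epsilon_j+o(1)\big)=1+\sum_{k\neq j}(\psi_i^k)'(d_i^j-d_i^k)=1+o\big(\max_k\lambda_i^k\big).
\]
Choosing $j$ with $\lambda_i^j$ maximal shows that all the scales are bounded. It follows that $\epsilon_j\lambda_i^j\to1$ for every $j$. Now \eqref{Psi} follows from the uniform convergence of $\psi_i^j$.
\end{proof}

\subsection{The proof of Theorem \ref{BalanceThm}}
\begin{proof}[Proof of (1) and (2)]
By Proposition \ref{ScaleProp}, each $S_j$ is normalized and we may take $\lambda_i^j=1$. By \eqref{Decomp} and \eqref{Psi},
\begin{equation}\label{Height}
x_3=\re(w+e_i)+O(1)\quad\text{on }P_i(R_0).
\end{equation}
The domain $C_i^j(R_0)$ lies within bounded distance of $p_i^j$. So \eqref{Height} and Lemma \ref{CoordLem} give (2).

For (1), it remains to show that the part of $\Sigma_i$ within a fixed distance of $p_i^j$ lies in $C_i^j(R')$ for a fixed $R'$. Choose $R$ so that $|dz/dw-1|\leq1/2$ on $P_i(R)$ for large $i$. By (2), the part in question misses $C_i^k(R)$ for $k\neq j$. By \eqref{Height}, its points in $P_i(R)$ satisfy $|\theta-d_i^j|\leq L$ for some fixed $L\geq R$. On the two segments $\{|\theta-d_i^j|\leq L,\ \sigma=\pm L\}$, the distance to $p_i^j$ is bounded. For $|\sigma|\geq L$, \eqref{Weier} gives
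\[
\re\big(ie^{-i\theta}\partial_\sigma X\big)=\cosh\sigma\ \re\frac{dz}{dw}\geq\frac12\cosh\sigma .
\]
Hence $\sigma$ is also bounded on the part in question, and (1) follows.
\end{proof}

We record one more consequence. On $P_i(R)$ the Gauss curvature is $-|dz/dw|^{-2}\cosh^{-4}\sigma\geq-4$. Together with the smooth convergence of the $C_i^j(R)$, this gives
\begin{equation}\label{Curv}
\sup_i\sup_{\Sigma_i}|A|<\infty .
\end{equation}

\begin{proof}[Proof of (3)]
Fix $k$. Write $\omega=w-d_i^k$ and $\delta=\delta_i^k$, so that $G=e^{i\omega}$. All integrals below are over the circle $|\omega|=2R_0$, which bounds $C_i^k(2R_0)$. The forms $G\,dh$ and $G^{-1}dh$ therefore have single-valued primitives $F_+$ and $F_-$ near this circle. We may choose them so that $X=\frac12(\overline{F_-}-F_+)$.

Since $X$ is harmonic, the torque form $\im(\overline X*dX)$ is closed on $\Sigma_i$, and so its integral over the circle vanishes. We have $*dX=\frac i2(d\overline{F_-}+dF_+)$, whence
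\[
\im(\overline X*dX)=\tfrac18\,d\big(|F_-|^2-|F_+|^2\big)+\tfrac14\re\big(F_-\,dF_+-F_+\,dF_-\big).
\]
Integrating by parts, we obtain
\begin{equation}\label{Torque}
\re\oint F_+\,dF_-=0 .
\end{equation}
The integral does not change if constants are added to $F_\pm$.

We now evaluate it. By \eqref{Decomp}, $dz/dw=u+b$, where
\[
u=(\psi_i^k)'(\omega),\qquad b=1+\sum_{j\neq k}(\psi_i^j)'(\omega+d_i^k-d_i^j).
\]
The function $b$ is holomorphic on the disk $|\omega|\leq\delta/2$. Let $B_\pm$ be primitives of $e^{\pm i\omega}b$ there. As $e^{\pm i\omega}(u+b)\,d\omega$ has no period, neither does $e^{\pm i\omega}u\,d\omega$. Lemma \ref{PrimLem} then gives functions $f_\pm$, bounded on the circle independently of $i$, with
\[
F_\pm=B_\pm+e^{\pm i\omega}f_\pm+\text{const},\qquad f_\pm=\mp i\,c_i^k\,\omega^{-2}+O(\omega^{-3}).
\]

Expand $\oint F_+\,dF_-$ into four terms. The term $\oint B_+\,dB_-$ vanishes by Cauchy's theorem. The term $\oint f_+u\,d\omega$ vanishes because its integrand is $O(\omega^{-4})$ at infinity. Integrating one of the two mixed terms by parts, we are left with
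\[
\oint F_+\,dF_-=\oint(f_+-f_-)\,b\,d\omega .
\]
By \eqref{Psi} and the Cauchy estimates, on the circle
\[
b(\omega)=b(0)-2\omega\sum_{j\neq k}\frac{c_i^j}{(d_i^k-d_i^j)^3}+O(\delta^{-4}).
\]
Also $\oint(f_+-f_-)\,d\omega=0$ and $\oint(f_+-f_-)\,\omega\,d\omega=4\pi c_i^k$. Therefore
\[
\oint F_+\,dF_-=-8\pi\sum_{j\neq k}\frac{c_i^j\,c_i^k}{(d_i^k-d_i^j)^3}+O(\delta^{-4}).
\]
The $d_i^j$ are real and $c_i^j\to c(S_j)$. Multiplying by $\delta^3$ and using \eqref{Torque} gives \eqref{Balance}.
\end{proof}

\section{The Sign of the Mass}\label{SignSec}
In this section $\Sigma\in\E(1,g)$ is normalized and contains a vertical line $Z$. We translate $\Sigma$ and choose the constant in $x_3^*$ so that $Z$ is the $x_3$-axis and, on the end,
\begin{equation}\label{ZW}
w=z+\frac cz+O(z^{-2}).
\end{equation}
We write $z=t+is$, so that $t=x_3$, and we set $\rho=|X|$.

\subsection{Consequences of the symmetry}
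\begin{lem}\label{AxisLem}
The line $Z$ is the axis of $\Sigma$, and $c$ is real. If $t_0$ is a regular value of $x_3$, then $\Sigma\cap\{x_3=t_0\}$ has exactly one unbounded component, and this component meets $Z$.
\end{lem}
\begin{proof}
Go to infinity along $Z$, so that $\theta\to\infty$ continuously. Putting $X=0$ in \eqref{Asymp} shows first that $\sigma$ stays bounded and then that $\re(e^{-i\theta}a)\to0$. Hence $a=0$.

Along $Z$ the normal is horizontal, so $w$ is real. Also $\nabla x_3$ is tangent to $Z$, so $dz$ is real along $Z$. Thus $dz/dw$ is real on a real half-line, and $c$ is real by \eqref{MassEq}.

Outside a compact set, the level set consists of the two rays $\{t=t_0,\ \pm s\gg1\}$. So it has exactly one unbounded component. By \eqref{Asymp}, the two rays leave in opposite horizontal directions. By Schwarz reflection, $\Sigma$ is invariant under the half-turn about $Z$. The half-turn preserves the unbounded component and exchanges its two ends, so it fixes a point of it.
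\end{proof}

\subsection{An identity that is sharp on the helicoid}
Define $r\geq0$ by $\rho=\sinh r$, and set
\[
\kappa=\frac{r\cosh r-\sinh r}{\sinh^3r},\qquad\varphi=\rho\kappa,\qquad\chi=\varphi\cosh r,\qquad\Psi=\chi+r .
\]
The function $\kappa$ is a smooth function of $\rho^2$ and decays exponentially in $r$. Comparing the derivatives of its numerator and denominator gives $0<\kappa\leq1/3$. Write $\varphi'=d\varphi/d\rho$. Then $\varphi'=r/(\sinh r\cosh r)-2\kappa$ and $\kappa\sinh^2r=r\coth r-1$, from which we get
\begin{equation}\label{ODE}
\varphi'+\kappa=\frac{1-\kappa}{1+\rho^2},\qquad\frac{d\chi}{dr}=1-2\kappa,\qquad\frac{d\Psi}{d\rho}=\frac{2(1-\kappa)}{\sqrt{1+\rho^2}} .
\end{equation}
In particular $\varphi'<1$, $\Psi(0)=0$, and $\chi(r)-r$ is bounded. We extend $\chi$ to an odd function of $r\in\Real$.

Let $Y=\kappa\,(x_1,x_2,0)$. This smooth vector field is the gradient of a function $\Phi$ of $\rho$ with $d\Phi/dr=\chi$. Off $Z$, let $n_\rho$ and $n_\perp$ be the radial and angular components of $n$. Then
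\[
\Div_\Sigma Y=\varphi'+\kappa-\varphi'n_\rho^2-\kappa\,n_\perp^2,\qquad|\nabla x_3|^2=n_\rho^2+n_\perp^2,
\]
and $|d\rho\wedge dx_3|=|n_\perp|\,dA$. Adding, completing the square and using \eqref{ODE}, we find
\begin{equation}\label{Identity}
\big(\Div_\Sigma Y+|\nabla x_3|^2\big)\,dA=\mathcal Q\,dA+|d\Psi\wedge dx_3|,
\end{equation}
where
\[
\mathcal Q=(1-\varphi')\,n_\rho^2+(1-\kappa)\Big(|n_\perp|-\frac1{\sqrt{1+\rho^2}}\Big)^2\geq0 .
\]
The function $\kappa$ was chosen so that $\mathcal Q$ vanishes on the helicoid of pitch $1$.

To integrate \eqref{Identity} we need the behavior of $\Phi$ and $\Psi$ on the end.

\begin{lem}\label{ErrorLem}
On the end, with $1$-forms measured in the metric $|dw|^2$,
\[
d\Phi=\chi(\sigma)\,d\sigma+O(|w|^{-2}).
\]
Where $|\sigma|\geq1$, we also have $\Psi=|\chi(\sigma)+\sigma|+O(|w|^{-2})$.
\end{lem}
\begin{proof}
By \eqref{Asymp} with $a=0$, we have $\rho^2=\sinh^2\sigma+\varepsilon\cosh^2\sigma$. Here $\varepsilon$ is a polynomial in $\tanh\sigma$, $a_\pm$ and $\overline{a_\pm}$ that vanishes when $a_\pm=0$. Thus
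\[
|\varepsilon|\leq C|w|^{-2},\qquad|d\varepsilon|\leq C|w|^{-3}+C|w|^{-2}e^{-2|\sigma|}.
\]
For $|\sigma|\leq1$ the claim follows because $\Phi$ is a smooth function of $\rho^2$. For $|\sigma|\geq1$, the difference $r-|\sigma|$ is a smooth function of $(e^{-2|\sigma|},\varepsilon)$ that vanishes when $\varepsilon=0$. Hence
\[
r=|\sigma|+O(|w|^{-2}),\qquad dr=d|\sigma|+O\big(|w|^{-3}+|w|^{-2}e^{-2|\sigma|}\big).
\]
Both claims now follow, since $d\Phi=\chi(r)\,dr$, $|d\chi/dr|\leq1$ and $\chi(r)=O(|\sigma|)$.
\end{proof}

\subsection{The proof of Theorem \ref{SignThm}}
\begin{proof}
For $R$ large, let $D_R\subset\Sigma$ be the compact domain bounded by the square $\max(|t|,|s|)=R$. The boundary integrals below are over this square, taken counterclockwise in the $z$-plane. Since $\Sigma$ is minimal and $*d\sigma=-d\theta$, the divergence theorem and Lemma \ref{ErrorLem} give
\begin{equation}\label{Term1}
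\int_{D_R}\Div_\Sigma Y=\oint*d\Phi=-\oint\chi(\sigma)\,d\theta+O(R^{-1}).
\end{equation}
Since $x_3$ is harmonic,
\begin{equation}\label{Term2}
\int_{D_R}|\nabla x_3|^2=\oint t\,ds=-\oint s\,dt .
\end{equation}

Let $t_0\in(-R,R)$ be a regular value of $x_3$. The part of $\{x_3=t_0\}$ outside $D_R$ consists of two rays, on which $\rho>0$ by \eqref{Asymp}. By Lemma \ref{AxisLem}, the arc of the level set that joins $z=t_0-iR$ to $z=t_0+iR$ inside $D_R$ passes through $Z$, where $\Psi=0$. The total variation of $\Psi$ on this arc is therefore at least the sum of its values at the two endpoints. By the coarea formula and Lemma \ref{ErrorLem},
\begin{equation}\label{Term3}
\begin{split}
\int_{D_R}|d\Psi\wedge dx_3|&\geq\int_{-R}^R\big(\Psi|_{z=t+iR}+\Psi|_{z=t-iR}\big)\,dt\\
&=-\oint\big(\chi(\sigma)+\sigma\big)\,dt+O(R^{-1}).
\end{split}
\end{equation}

Inserting \eqref{Term1}, \eqref{Term2} and \eqref{Term3} into \eqref{Identity} gives
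\[
\int_{D_R}\mathcal Q\,dA\leq-\oint\chi(\sigma)\,d(\theta-t)+\oint(\sigma-s)\,dt+O(R^{-1}).
\]
By \eqref{ZW}, $\chi(\sigma)-s$ is bounded and $d(\theta-t)=O(R^{-2})$ on the square. So we may replace $\chi(\sigma)$ by $s$ at the cost of another error $O(R^{-1})$. After an integration by parts, the two integrals become
\[
\oint(\theta-t)\,ds+(\sigma-s)\,dt=\im\oint(w-z)\,dz=2\pi c .
\]
Letting $R\to\infty$, we conclude that
\[
2\pi c\geq\int_\Sigma\mathcal Q\,dA\geq0 .
\]

If $c=0$, then $n_\rho\equiv0$ off $Z$. The horizontal radial field is then tangent to $\Sigma$, so $\Sigma$ is ruled. By Catalan's theorem $\Sigma$ is a plane or a helicoid, contrary to $g\geq1$. Hence $c>0$.
\end{proof}

\section{Proof of Theorem \ref{MainThm}}\label{MainSec}
We first observe that, in Theorem \ref{BalanceThm},
\begin{equation}\label{Attract}
\text{if }\re\big(c(S_j)\,c(S_l)\big)>0\text{ for all }j<l,\text{ then }l=1 .
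\end{equation}
Indeed, suppose $l\geq2$ and take $k=l$ in \eqref{Balance}. Every term of the sum is positive, and the term $j=l-1$ equals the constant $\re(c(S_{l-1})c(S_l))$. So the limit cannot be zero.

\begin{proof}[Proof of Theorem \ref{MainThm}]
Apply Theorem \ref{BalanceThm}. We claim that each $p_i^j$ stays within bounded distance of the $x_3$-axis $Z$.

As $g_j\geq1$, there is a zero $q_i$ of $dh$ in $C_i^j(R_0)$. The half-turn about $Z$ preserves $\Sigma_i$ and takes $q_i$ to a zero $q_i'$ of $dh$ at the same height. By the proof of Lemma \ref{CoordLem}, $q_i'$ lies in some $C_i^k(R_0)$. By part (2) of Theorem \ref{BalanceThm}, $k=j$ for large $i$. Hence $|q_i-q_i'|$, which is twice the distance from $q_i$ to $Z$, is bounded. This proves the claim.

After passing to a further subsequence and translating the $S_j$, we may therefore take $p_i^j\in Z$. Then each $\Sigma_i-p_i^j$ contains $Z$, and so does its limit $S_j$. By Theorem \ref{SignThm}, all the $c(S_j)$ are real and positive. By \eqref{Attract}, $l=1$. Thus $g_1=g$, and the vertical translates $\Sigma_i-p_i^1$ converge to $\Sigma_\infty=S_1\in\E(1,g)$.

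Finally, suppose no constant $C(g)$ as in the statement exists. Then some sequence violates one of the two bounds by an amount tending to infinity. But along a subsequence the curvature is bounded by \eqref{Curv}, and $C_i^1(R_0)$ has genus $g$ and bounded diameter. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GeneralCor}]
Normalize a given sequence in $\E(1,g)$ and apply Theorem \ref{BalanceThm}. If $l\geq2$, then $1\leq g_j<g$ for all $j$, and so $|\arg c(S_j)|<\pi/4$ by hypothesis. All the products $c(S_j)c(S_l)$ then have positive real part, contradicting \eqref{Attract}. Hence $l=1$, and translates of a subsequence converge to an element of $\E(1,g)$. That surfaces containing their axis satisfy the hypothesis is Theorem \ref{SignThm}.
\end{proof}

\end{document}
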